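\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hc}{\mathcal{H}_{\mathrm c}}
\newcommand{\usol}{u_{\mathrm{sol}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution without decay assumptions]{Soliton resolution for the Benjamin--Ono equation without decay assumptions}
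\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for the Benjamin--Ono equation on the line for every real datum in $H^s(\R)$, $s>-1/2$. For large times, the solution is the sum of a unique multisoliton solution, possibly of infinite order, of a linear wave with an explicit phase correction, and of a remainder which tends to $0$ in $H^s$. We determine exactly when the phase correction can be dropped, and we give a sharp condition on the velocities under which the multisoliton can be replaced by a plain sum of solitons.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

We study the large-time behavior of real-valued solutions of the Benjamin--Ono equation on the line,
\begin{equation}\label{BO}
\partial_tu-\partial_x|D|u+\partial_x(u^2)=0,\qquad u(0)=u_0,\qquad D:=-\ii\partial_x .
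\end{equation}
This model of internal waves in deep water \cite{Be} is globally well-posed in $H^s(\R)$ for every $s>-1/2$, by a theorem of Killip, Laurens and Vi\c{s}an \cite{KLV}. Its solitons are the solutions
\[
R_p(x-c_pt),\qquad R_p(x):=\frac{2\Im p}{|x+p|^2},\qquad c_p:=\frac1{\Im p},
\]
where $p$ lies in the upper half-plane $\C_+$. The soliton resolution conjecture predicts that every solution eventually splits into solitons and radiation.

Gassot, G\'erard and Miller \cite{GGM} proved the conjecture for data with $u_0,xu_0\in H^1$ and $x^2u_0\in\R+L^2$. Gassot and G\'erard \cite{GG} then treated the data in $L^2$ which are infinite sums of profiles $R_p$; these produce infinitely many solitons and no radiation. Pan and Tian obtained resolution in $H^s$, $s>-1/2$, with free radiation, first when $\langle x\rangle^\beta u_0\in H^s$ for some $\beta>1/2$ \cite{PT1}, and then when $u_0\in H^s\cap L^1$ \cite{PT2}. They also showed that these statements do not survive a weakening of the decay assumption. For general data, the results we know of are local in space: Badreddine, Killip and Vi\c{s}an \cite{BKV2} found the limit of an $L^2$ solution in every bounded window moving at constant speed, and this was extended to $H^s$ in \cite{PT1}. Such windows do not see the radiation.

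Our purpose is to describe the solution globally in space for every $u_0\in H^s(\R)$. Both the soliton part and the radiation have to be adapted to the lack of decay.

\begin{definition}[Multisolitons and modified linear flow]
A \emph{multisoliton} is an element of $L^2(\R)$ of the form $\sum_kR_{q_k}$, $q_k\in\C_+$, where the sum is empty, finite or infinite. A \emph{multisoliton solution} is a solution of \eqref{BO} with such a datum. An empty, finite or infinite sequence $(p_j)$ in $\C_+$ is \emph{admissible} if $\Im p_j$ is strictly increasing and $\sum_jc_{p_j}<\infty$.

Given a real $u_0\in H^s(\R)$, $s>-1/2$, let $\Phi$ be its primitive vanishing at $0$, which is a continuous function. We define $\mathcal S(t)$ by
\begin{equation}\label{eq:S}
\widehat{\mathcal S(t)f}(\xi):=\exp\Big(\ii t\xi|\xi|+\ii\operatorname{sgn}(\xi)\,\Phi(-2t|\xi|)\Big)\widehat f(\xi),\qquad \Phi(x)=\int_0^xu_0 .
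\end{equation}
\end{definition}

The operator $\mathcal S(t)$ preserves real functions and all Sobolev norms. It differs from the free flow $\ee^{t\partial_x|D|}$ by the integral of the \emph{initial datum} along the path of a wave packet. This is a correction of the type introduced by Dollard \cite{Do} in long-range scattering.

\begin{theorem}[Soliton resolution in the well-posedness class]\label{thm:main}
Let $s>-1/2$, let $u_0\in H^s(\R)$ be real-valued, and let $u$ be the solution of \eqref{BO}. There exist an admissible sequence $(p_j)$ and real-valued functions $u_\infty^\pm\in H^s(\R)$, with $|\widehat u_\infty^+|=|\widehat u_\infty^-|$, such that
\begin{equation}\label{eq:res1}
\lim_{N\to\infty}\limsup_{t\to\pm\infty}\Big\|u(t)-\sum_{j\le N}R_{p_j}(\cdot-c_{p_j}t)-\mathcal S(t)u_\infty^\pm\Big\|_{H^s}=0 .
\end{equation}
Moreover, there is a unique multisoliton solution $U$ such that
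\begin{equation}\label{eq:res2}
\lim_{t\to\pm\infty}\big\|u(t)-U(t)-\mathcal S(t)u_\infty^\pm\big\|_{H^s}=0 .
\end{equation}
\end{theorem}

We call $(p_j)$ the \emph{soliton parameters} of $u_0$. They are expressed through the Lax operator in Section~\ref{sec:explicit}. The solution $U$ is singled out by the next result.

\begin{theorem}[Inverse problem for multisolitons]\label{thm:inverse}
Every admissible sequence is the sequence of soliton parameters of exactly one multisoliton.
\end{theorem}

The finite case is due to Sun \cite{Sun}. Existence in the infinite case, asked about in \cite{GG}, is \cite[Theorem 1.1(ii)]{PT2}. Our contribution to Theorem~\ref{thm:inverse} is uniqueness.

We can now decide when the resolution takes its classical form. Set
\[
\usol(t,x):=\sum_jR_{p_j}(x-c_{p_j}t),
\]
a uniformly convergent series.

\begin{corollary}[Free radiation and the full soliton series]\label{cor}
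In the setting of Theorem~\ref{thm:main}, the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In \eqref{eq:res2}, $\mathcal S(t)u_\infty^\pm$ can be replaced by a free wave $\ee^{t\partial_x|D|}w^\pm$, $w^\pm\in H^s$, if and only if either $u_\infty^\pm=0$, or the means $\frac1T\int_0^T\ee^{\ii\Phi(\mp x)}\dd x$ converge as $T\to+\infty$ to a number of modulus one.
\item If $\sum_jjc_{p_j}<\infty$, then $U$ can be replaced by $\usol$ in \eqref{eq:res2}. If $(c_j)$ is any strictly decreasing summable sequence with $\sum_jjc_j=\infty$, there is a multisoliton with $c_{p_j}=c_j$ for which $\usol(t)\notin L^2(\R)$ for every $t$.
\item If $1/2\le r\le s$, then $\|u(t)-\usol(t)-\mathcal S(t)u_\infty^\pm\|_{\dot H^r}\to0$ as $t\to\pm\infty$. If $s>1/2$, then $\|u(t)-\usol(t)\|_{L^\infty}\to0$.
\end{enumerate}
\end{corollary}

Let us comment on these statements. When $u_0$ is a multisoliton, $u_\infty^\pm=0$, and \eqref{eq:res1} and (iii) give back the asymptotics of \cite{GG}. It is left open there whether $\usol(t)$ belongs to $L^2$; by (ii), it need not. When $u_0\in L^1$, the criterion in (i) holds, in agreement with \cite{GGM,PT1,PT2}. It fails for smooth data which are arbitrarily small in any given $H^s$, see Remark~\ref{rem:ex}. We obtain no rate of convergence, and we do not determine which pairs $((p_j),u_\infty^+)$ occur when $u_\infty^+\neq0$.

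As in \cite{GGM,GG}, the starting point is G\'erard's explicit formula \cite{Ge}. The main new ingredient is an exact identity which compares the nonlinear evolution with the linear group $\ee^{\ii tL_{u_0}^2}$, where $L_{u_0}$ is the Lax operator of the datum. Its error terms involve $u_0$ only through Hankel operators, and they can be estimated with no decay of $u_0$ and no dispersive estimate on $u(t)$.

Section~\ref{sec:explicit} sets up the explicit formula for rough data. In Section~\ref{sec:scat} we find the asymptotics of $\ee^{\ii tL_{u_0}^2}$, and in Section~\ref{sec:rad} we compare this group with the nonlinear evolution. Theorem~\ref{thm:inverse} is proved in Section~\ref{sec:inverse}, and Theorem~\ref{thm:main} and Corollary~\ref{cor} in Section~\ref{sec:res}.

\section{The explicit formula for rough data}\label{sec:explicit}

We write $\langle f,g\rangle=\int f\overline g$, $\|f\|=\|f\|_{L^2}$ and $\widehat f(\xi)=\int\ee^{-\ii x\xi}f(x)\dd x$. Let $\Pi=\one_{[0,\infty)}(D)$, $H^r_+=\Pi H^r(\R)$ and $L^2_+=H^0_+$. Elements of $L^2_+$ are identified with their holomorphic extensions to $\C_+$, and evaluation at $z\in\C_+$ is a bounded functional. The operator $X^*$ acts by $\widehat{X^*f}=\ii\widehat f\,'$ on the domain $\mathcal D(X^*)=\{f\in L^2_+:\widehat f\in H^1(0,\infty)\}$, and $I_+(f):=\widehat f(0^+)$. The Lax operator is
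\[
L_uf:=Df-\Pi(uf).
\]
Throughout, $u_0\in H^s$ is real, $\sigma\in(-1/2,0)$ satisfies $\sigma\le s$, and
\[
\rho:=\sigma+1,\qquad L:=L_{u_0},\qquad v:=\Pi u_0 .
\]
We shall use the following known results.
\begin{enumerate}[label=(\Alph*)]
\item \cite{KLV} The flow of \eqref{BO} is continuous on $H^\sigma$, and solutions issued from a bounded subset of $H^\sigma$ stay bounded in $H^\sigma$, uniformly in time. The operator $L$ is self-adjoint on $L^2_+$ and bounded below, with form domain $H^{1/2}_+$ and essential spectrum $[0,\infty)$.
\item \cite{Wu}, \cite[Theorem 1.4]{BKV1} All eigenvalues of $L$ are negative and simple. We list them as $\lambda_1<\lambda_2<\dots$. The normalized eigenfunctions $\varphi_j$ can be chosen so that
\[
\langle v,\varphi_j\rangle=\sqrt{2\pi|\lambda_j|},\qquad I_+(\varphi_j)=\sqrt{2\pi/|\lambda_j|}.
\]
\item \cite[Proposition 3.1 and Section 5]{GG} If $u_0\in L^2$, then $\varphi_j\in\mathcal D(X^*)$, the number $p_j:=-\langle X^*\varphi_j,\varphi_j\rangle$ satisfies $c_{p_j}=2|\lambda_j|$, and
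\begin{equation}\label{eq:gamma}
(X^*+p_j)\varphi_j=\gamma_j:=\frac{\ii}{\sqrt{2\pi|\lambda_j|}}(L-\lambda_j)^{-1}\big(v-\langle v,\varphi_j\rangle\varphi_j\big),
\end{equation}
where the inverse is taken on $\varphi_j^\perp$.
\item \cite{Ge}, \cite[Lemma 4.1]{GGM} If $u_0$ is a Schwartz function, the formula
\[
\Omega_tf(z):=\frac1{2\ii\pi}I_+\big((X^*-2tL-z)^{-1}f\big),\qquad z\in\C_+,
\]
defines a unitary operator on $L^2_+$, with $\Omega_tv=\Pi u(t)$ and $\Omega_tL=L_{u(t)}\Omega_t$. In particular,
\begin{equation}\label{eq:inv}
\big[\Omega_t(X^*-2tL-z)f\big](z)=\frac{I_+(f)}{2\ii\pi},\qquad f\in\mathcal D(X^*)\cap H^1_+ .
\end{equation}
\end{enumerate}
By (A) and (B), the orthogonal complement $\Hc$ of the eigenfunctions is the range of $\one_{(0,\infty)}(L)$.

\begin{lemma}\label{lem:scale}
Let $\tau>-1/2$ and let $u$ range over a bounded set of real functions in $H^\tau$. For $\kappa$ large enough, $L_u+\kappa\geq1$ and, uniformly in $u$,
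\begin{equation}\label{eq:scale}
\|(L_u+\kappa)^rf\|\simeq\|f\|_{H^r},\qquad -\tfrac12\le r\le\tau+1 .
\end{equation}
If $u_n\to u$ in $H^\tau$, then $L_{u_n}\to L_u$ in the norm resolvent sense, and
\begin{equation}\label{eq:conv}
\psi(L_{u_n})\Pi u_n\to\psi(L_u)\Pi u\quad\text{in }L^2
\end{equation}
for every continuous $\psi$ with $\psi(\lambda)=O(|\lambda|^{-1/2})$ at infinity.
\end{lemma}

\begin{proof}
Let $0<\delta<\min(1/2,\tau+1/2)$. For $1/2\le r\le\tau+1$, the Sobolev product law gives $\|uf\|_{H^{r-1}}\lesssim\|u\|_{H^\tau}\|f\|_{H^{r-\delta}}$. Thus, for large $\kappa$, $L_u+\kappa$ is a small perturbation of $D+\kappa$, and is an isomorphism from $H^r_+$ onto $H^{r-1}_+$ depending continuously on $u$. The case $r=1/2$ gives resolvent convergence, and gives \eqref{eq:scale} for $|r|\le1/2$ by duality and interpolation. The other values of $r$ follow by induction. Finally, $(L_{u_n}+\kappa)^\tau\Pi u_n$ is bounded in $L^2$, so it suffices to check \eqref{eq:conv} for compactly supported $\psi$. It then follows from the convergence of $(L_{u_n}+\kappa)^{-1}\Pi u_n$ in $L^2$.
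\end{proof}

We can therefore write
\begin{equation}\label{eq:decomp}
v=\sum_j\sqrt{2\pi|\lambda_j|}\,\varphi_j+v_{\mathrm c},\qquad v_{\mathrm c}:=\one_{(0,\infty)}(L)v\in H^s_+,
\end{equation}
where the series converges in $H^{s+1}$ and $\sum_j|\lambda_j|<\infty$.

Fix real Schwartz functions $u_0^n\to u_0$ in $H^\sigma$, and mark the associated objects with an exponent $n$. By (A), one value of $\kappa$ serves in Lemma~\ref{lem:scale}, with $\tau=\sigma$, for all the potentials $u^n(t)$ and $u(t)$. For each $t$, \emph{we define $\Omega_t$ as the limit of a subsequence of $(\Omega_t^n)_n$ in the weak operator topology}. The choice of the subsequence plays no role below.

\begin{lemma}\label{lem:Omega}
The operator $\Omega_t$ is a contraction of $L^2_+$. It is bounded on $H^r_+$ uniformly in $t$ for $-1/2\le r\le s+1$, and $\Omega_tv=\Pi u(t)$. The statements in \textup{(C)} hold for $u_0\in H^s$, and
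\begin{equation}\label{eq:Omegaphi}
(z+2t\lambda_j+p_j)\,\Omega_t\varphi_j(z)=\frac{\ii}{\sqrt{2\pi|\lambda_j|}}+\Omega_t\gamma_j(z),\qquad z\in\C_+ .
\end{equation}
\end{lemma}

The extension of (C) to $H^s$ is also proved in \cite{PT1}.

\begin{proof}
Passing to the limit in (D), we get
\[
\Omega_t(L+\kappa)^{-1}=(L_{u(t)}+\kappa)^{-1}\Omega_t,\qquad \Omega_t(L+\kappa)^{-1}v=(L_{u(t)}+\kappa)^{-1}\Pi u(t).
\]
Suppose that $u(t)$ is bounded in $H^\tau$ for some $\tau\in[\sigma,s]$. By \eqref{eq:scale}, $\Omega_t$ is then uniformly bounded on $H^r_+$ for $-1/2\le r\le\tau+1$, and $\Pi u(t)=\Omega_tv$ is bounded in $H^{\min(\tau+1,s)}$. Starting from $\tau=\sigma$, we reach $\tau=s$ in finitely many steps.

As $\lambda_j$ is simple and isolated, Lemma~\ref{lem:scale} and (B) give $\lambda_j^n\to\lambda_j$, and $\varphi_j^n\to\varphi_j$, $\gamma_j^n\to\gamma_j$ in $L^2$. Choose $h$ with $\widehat h\in C_c^\infty(0,\infty)$ and $\langle\varphi_j,h\rangle\ne0$. The identity $p_j^n\langle\varphi_j^n,h\rangle=\langle\gamma_j^n,h\rangle-\langle\varphi_j^n,xh\rangle$ shows that $p_j^n$ converges. Since $X^*$ is closed, (C) passes to the limit. So does \eqref{eq:Omegaphi}, which for Schwartz data is \eqref{eq:inv} with $f=\varphi_j$.
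\end{proof}

\section{Scattering for the Lax operator}\label{sec:scat}

The goal of this section is the following statement, in which $\ee^{\ii\Phi}$ is a multiplication operator.

\begin{proposition}[Modified asymptotic completeness]\label{prop:W}
There are isometries $W_\pm:\Hc\to L^2_+$ such that $W_\pm\psi(L)=\psi(D)W_\pm$ for every bounded Borel function $\psi$, and
\[
\lim_{t\to\pm\infty}\big\|\ee^{\ii tL^2}f-\ee^{\ii\Phi}\ee^{\ii tD^2}W_\pm f\big\|=0,\qquad f\in\Hc .
\]
\end{proposition}

We first need a representation of the resolvent up to the positive axis. Pan and Tian \cite{PT1} proved that the positive spectrum of $L$ is absolutely continuous, by means of a gauge conjugation on the whole line, a Fredholm equation, a zero-flux identity and dyadic tail estimates. The proof of Lemma~\ref{lem:LAP} below has the same scheme, whose last steps go back to Agmon \cite{Ag}. We give it in full because we need the form of the resolvent and not only the spectral type.

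For $j\in\mathbb Z$, let $[f]_{r,j}$ be the norm of $f$ in $H^r(j-1,j+1)$, and let $\ell^qH^r$ be the space of those $f$ with $([f]_{r,j})_j\in\ell^q$. Then $\ell^2H^r=H^r$ and, since $\rho>1/2$,
\begin{equation}\label{eq:prod}
[fg]_{r,j}\lesssim[f]_{r,j}[g]_{\rho,j},\qquad r\in\{\sigma,\rho\}.
\end{equation}
In particular $\ee^{\pm\ii\Phi}\in\ell^\infty H^\rho$, and multiplication by $u_0$ maps $\ell^\infty H^\rho$ to $H^\sigma$, and $H^\rho$ to $\ell^1H^\sigma$. Let $(\theta_j)$ be a smooth partition of unity made of the integer translates of a function in $C_c^\infty(-1,1)$. It gives a meaning to the integral of an element of $\ell^1H^\sigma$. For $F\in\ell^1H^\sigma$ and $\pm\Im z\ge0$, put
\[
G_0^\pm(z)F(x):=\ii\int_{\mp\infty}^x\ee^{\ii z(x-y)}F(y)\dd y,\qquad G^\pm(z):=\ee^{\ii\Phi}G_0^\pm(z)\ee^{-\ii\Phi}.
\]
Then $(D-u_0-z)G^\pm(z)F=F$. The map $z\mapsto G^\pm(z)F$ is continuous into $H^\rho_{\mathrm{loc}}$, and, locally uniformly in $z$,
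\begin{equation}\label{eq:G}
[G^\pm(z)F]_{\rho,j}\lesssim\sum_{i:\ \pm(j-i)\ge-1}[F]_{\sigma,i}.
\end{equation}
Finally, $M(z):=(D-z)^{-1}(1-\Pi)$ is bounded from $H^\sigma$ to $H^\rho$ and depends continuously on $z$ for $\Re z>0$.

\begin{lemma}\label{lem:LAP}
Let $g\in L^2_+$ be a Schwartz function. There are continuous $H^\rho$-valued functions $k^\pm$, defined near $(0,\infty)$ in the half-planes $\{\pm\Im z\ge0\}$, such that
\begin{equation}\label{eq:resolvent}
(L-z)^{-1}g=k^\pm(z)+G^\pm(z)\big(g+u_0k^\pm(z)\big),\qquad\pm\Im z>0 .
\end{equation}
\end{lemma}

\begin{proof}
The two signs are alike, and we take the upper one. Let $f=(L-z)^{-1}g\in H^\rho_+$ and $k=-M(z)(u_0f)$. Then $(D-u_0-z)(f-k)=g+u_0k$. This gives \eqref{eq:resolvent}, together with
\[
k+K(z)k=-M(z)\big(u_0G^+(z)g\big),\qquad K(z)k:=M(z)\big(u_0k+u_0G^+(z)(u_0k)\big).
\]
Approximate the displayed factors $u_0$ in $H^\sigma$ by test functions, leaving $\Phi$ unchanged. Using \eqref{eq:prod}, \eqref{eq:G} and Rellich's theorem, we see that $K(z)$ is compact on $H^\rho$, and that $K(z)$ and the right-hand side are norm continuous up to the real axis. By the Fredholm alternative, it remains to show that $1+K(\lambda)$ is injective for $\lambda>0$.

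Let $k+K(\lambda)k=0$, and set $n=G^+(\lambda)(u_0k)\in\ell^\infty H^\rho$ and $h=k+n$. Then
\begin{equation}\label{eq:hom}
k=-M(\lambda)(u_0h),\qquad(D-\lambda)h=\Pi(u_0h).
\end{equation}
We shall prove that $n\in H^\rho$. The second equation then shows that $h\in H^\rho_+$ and $Lh=\lambda h$, so that $h=0$ by (B), and $k=0$.

\emph{Step 1: $n$ vanishes at both ends.} The function $\widetilde n=\ee^{-\ii\Phi-\ii\lambda x}n$ has derivative $\ii\ee^{-\ii\Phi-\ii\lambda x}u_0k\in\ell^1H^\sigma$. It tends to $0$ at $-\infty$ and to some $c$ at $+\infty$. Integrating $(|\widetilde n|^2)'$, and using that $u_0|k|^2$ is real and $\Pi k=0$, we obtain
\[
|c|^2=-2\Im\int u_0k\overline n=2\Im\langle u_0h,k\rangle=-2\Im\langle(D-\lambda)k,k\rangle=0 .
\]
Hence we also have $n=G^-(\lambda)(u_0k)$.

\emph{Step 2: decay.} Let $J_0=\{0\}$ and $J_l=\{j:2^{l-1}\le|j|<2^l\}$ for $l\ge1$, and set
\[
A_l=\Big(\sum_{j\in J_l}[u_0]_{\sigma,j}^2\Big)^{1/2},\quad B_l=\Big(\sum_{j\in J_l}[k]_{\rho,j}^2\Big)^{1/2},\quad N_l=\max_{j\in J_l}[n]_{\rho,j},\quad e_l=A_lB_l .
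\]
Thus $A\in\ell^2$ and $e\in\ell^1$. By Step 1 and \eqref{eq:G},
\[
N_l\lesssim(\Sigma e)_l:=\sum_{m\ge l-1}e_m .
\]
The convolution kernel of $M(\lambda)$ and its derivatives are $O(1/|x|)$ for $|x|\ge1$. In the first equation of \eqref{eq:hom}, split $u_0h$ into the pieces $\sum_{i\in J_m}\theta_iu_0h$. If $|l-m|\le2$, the boundedness of $M(\lambda)$ shows that the $m$-th piece contributes $O(e_m+A_mN_m)$ to $B_l$. Otherwise, the kernel bound shows that it contributes $O\big(2^{l/2-\max(l,m)}(e_m+2^{m/2}A_mN_m)\big)$. Summing over $m$ and multiplying by $A_l$, we get
\begin{gather*}
e_l\le C2^{-l/2}A_l+CA_l(\mathcal Te)_l,\\
(\mathcal Te)_l:=\sum_{|m-l|\le2}e_m+\sum_m2^{-|l-m|/2}A_m(\Sigma e)_m .
\end{gather*}
Let $\mathcal Y\subset\ell^1$ be the space of sequences with norm $\|2^{l/2}e_l\|_{\ell^2}$. The map $\Sigma$ is bounded from $\ell^1$ to $\ell^\infty$, and from $\mathcal Y$ to itself. It follows that
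\[
\|\mathcal Te\|_{\ell^2}\lesssim\|e\|_{\ell^1},\qquad\sup_l2^{l/2}|(\mathcal Te)_l|\lesssim\|e\|_{\mathcal Y}.
\]
For $l_0$ large, the positivity preserving operator $\mathcal T_0=C\one_{l\ge l_0}A\mathcal T$ therefore has norm at most $1/2$ both on $\ell^1$ and on $\mathcal Y$. We have $e\le e^0+\mathcal T_0e$, where $e^0_l=\one_{l<l_0}e_l+C2^{-l/2}A_l$ belongs to $\mathcal Y$. Iterating in $\ell^1$ gives $e\le\sum_{q\geq0}\mathcal T_0^qe^0\in\mathcal Y$. Hence $N\in\mathcal Y$, which implies $n\in H^\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
It suffices to show that $\ee^{-\ii tD^2}\ee^{-\ii\Phi}\ee^{\ii tL^2}f$ has a limit $W_\pm f\in L^2_+$. Indeed, $W_\pm$ is then an isometry intertwining the groups generated by $L^2$ and $D^2$, while $L\geq0$ on $\Hc$ and $D\geq0$ on $L^2_+$. By density we take $f=\zeta(L)g$, with $\zeta\in C_c(0,\infty)$ and $g$ as in Lemma~\ref{lem:LAP}. Stone's formula gives
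\[
\ee^{\ii tL^2}f=\sum_\pm\frac{\pm1}{2\ii\pi}\int\ee^{\ii t\lambda^2}\zeta(\lambda)\Big(k^\pm(\lambda)+\ee^{\ii\Phi}G_0^\pm(\lambda)F^\pm(\lambda)\Big)\dd\lambda,
\]
where $F^\pm=\ee^{-\ii\Phi}(g+u_0k^\pm)$ is continuous with values in $\ell^1H^\sigma$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near the support of $\zeta$. On this support, $k^\pm(\lambda)$ and $G_0^\pm(\lambda)(1-\chi(D))F^\pm(\lambda)=\frac{1-\chi(D)}{D-\lambda}F^\pm(\lambda)$ are continuous with values in $L^2$. Their contributions tend to $0$ in $L^2$ by the Riemann--Lebesgue lemma.

For $y\in\R$, define $h_y^\pm\in L^2_+$ by
\[
\widehat{h_y^\pm}(\lambda):=\ee^{-\ii\lambda y}\zeta(\lambda)\big(\chi(D)F^\pm(\lambda)\big)(y).
\]
Since $|\chi(D)F(y)|\lesssim\sum_j\langle y-j\rangle^{-2}[F]_{\sigma,j}$, we have
\[
\int\|h_y^\pm\|\dd y\lesssim1+\sum_j[u_0]_{\sigma,j}\Big(\int|\zeta(\lambda)|^2[k^\pm(\lambda)]_{\rho,j}^2\dd\lambda\Big)^{1/2}<\infty
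\]
by the Cauchy--Schwarz inequality. By Fubini's theorem,
\[
\ee^{-\ii\Phi}\ee^{\ii tL^2}f=\int\Big(\one_{(y,\infty)}\ee^{\ii tD^2}h_y^++\one_{(-\infty,y)}\ee^{\ii tD^2}h_y^-\Big)\dd y+o_{L^2}(1).
\]
For $h\in L^2_+$ and fixed $y$, stationary phase shows that $\one_{(y,\infty)}\ee^{\ii tD^2}h\to0$ in $L^2$ as $t\to+\infty$, and that $\one_{(-\infty,y)}\ee^{\ii tD^2}h\to0$ as $t\to-\infty$. Dominated convergence yields the claim, with $W_\pm f=\int h_y^\mp\dd y$.
\end{proof}

The gauge factor can be moved to the Fourier side.

\begin{lemma}\label{lem:Dollard}
For every $w\in L^2_+$, $\|\ee^{\ii\Phi}\ee^{\ii tD^2}w-\mathcal S(t)w\|\to0$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
We may assume $\widehat w\in C_c^\infty(0,\infty)$. Write $\Phi=\Phi_1+\Psi$ with $\Psi=-\partial_x(1+D^2)^{-1}u_0\in H^\rho$, so that $\Phi_1'\in L^2$. We have $\Psi\in L^2$, $\|\ee^{\ii tD^2}w\|_{L^\infty}\to0$ and $\Psi(-2t\xi)\to0$ for $\xi\neq0$. Hence we may replace $\Phi$ by $\Phi_1$ in both terms.

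Factor $\ee^{\ii tD^2}=V_tZ_t$, where $Z_t$ is the multiplication by $\ee^{-\ii x^2/4t}$ and $V_t$ is the unitary operator $V_tf(x)=(-4\ii\pi t)^{-1/2}\ee^{-\ii x^2/4t}\widehat f(-x/2t)$. With $w_t=\ee^{\ii\Phi_1(-2tD)}w$, we have $\ee^{\ii\Phi_1}V_tw=V_tw_t$. The norm to be estimated is thus at most
\[
\|(Z_t-1)w\|+\|(Z_t-1)w_t\|\lesssim|t|^{-1/2}\big(\|xw\|+\|xw_t\|\big).
\]
Now $\|xw_t\|\lesssim1+|t|\,\|\Phi_1'(-2t\xi)\widehat w(\xi)\|_{L^2_\xi}\lesssim1+|t|^{1/2}\|\Phi_1'\|_{L^2(|x|\ge c|t|)}$ for some $c>0$, and this is $o(|t|^{1/2})$.
\end{proof}

\section{The radiation limit}\label{sec:rad}

We come to the central step of the paper.

\begin{proposition}[The nonlinear evolution on the continuous subspace]\label{prop:rad}
For every $f\in\Hc$, $\|\Omega_tf-\ee^{\ii tL^2}f\|\to0$ as $t\to\pm\infty$.
\end{proposition}

We treat $t\to+\infty$; the other case only requires replacing $W_+$ by $W_-$ and $t$ by $|t|$ in the estimates. Set
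\[
E_t:=\ee^{-\ii tL^2},\qquad\phi_t(\lambda):=\frac{\ee^{-\ii t\lambda^2}-1}{\lambda},\qquad|f|_*:=\|(L+\kappa)^{-1/2}f\|.
\]
Let $g\in L^2_+$ have Fourier support in $[0,\Lambda]$, and consider the antilinear Hankel operator $H_gf:=\Pi(g\overline f)$. It is Hilbert--Schmidt on $L^2_+$, its norm is at most $\|g\|_{L^\infty}$, and
\begin{equation}\label{eq:sym}
\langle fh,g\rangle=\langle h,H_gf\rangle=\langle f,H_gh\rangle,\qquad f,h\in L^2_+ .
\end{equation}
Since $H_gf$ depends only on the restriction of $\widehat f$ to $[0,\Lambda]$, Lemmas~\ref{lem:scale} and~\ref{lem:Omega} give
\begin{equation}\label{eq:Hankel}
\|H_gf\|+\|H_g\Omega_tf\|\le C\|g\|_{L^\infty}|f|_* .
\end{equation}
Here $C$ depends on $\Lambda$ but not on $t$, and it can be taken the same for all the data $u_0^n$.

\begin{lemma}[Comparison identity]\label{lem:id}
If $u_0$ is a Schwartz function, then
\begin{multline}\label{eq:id}
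\Omega_tE_tg=g-H_g\big(\phi_{-t}(L)v\big)-g\cdot\Omega_t\phi_t(L)v\\
-\ii\int_0^t\Big(\Omega_tE_{t-\tau}v\cdot H_g(E_{-\tau}v)+\Omega_tE_{t-\tau}Lv\cdot H_g\big(\phi_{-\tau}(L)v\big)\Big)\dd\tau,
\end{multline}
where the dots denote pointwise products.
\end{lemma}

\begin{proof}
Let $S^*_\eta h=\Pi(\ee^{-\ii\eta x}h)$ and $\Delta_\eta=\ii(S_\eta^*-1)/\eta$ for $\eta>0$. Then $h\in\mathcal D(X^*)$ exactly when $\Delta_\eta h$ converges in $L^2$ as $\eta\to0$, and the limit is $X^*h$. As in \cite{Ge,BKV2}, a computation on the Fourier side gives
\begin{equation}\label{eq:comm}
[\Delta_\eta,L]h=\ii S_\eta^*h-\frac{\ii}{2\pi\eta}\int_0^\eta\widehat h(\xi)S^*_{\eta-\xi}v\dd\xi .
\end{equation}
Let $f\in\mathcal D(X^*)$ belong to every $H^r_+$. By Duhamel's formula,
\[
[\Delta_\eta,E_t]f=-\ii\int_0^tE_{t-\tau}\big([\Delta_\eta,L]L+L[\Delta_\eta,L]\big)E_\tau f\dd\tau .
\]
For $h\in H^1_+$, we have $\widehat{Lh}(\xi)=\xi\widehat h(\xi)-\widehat{u_0h}(\xi)$ for $\xi>0$, so that the mean of $|\widehat{Lh}+\langle h,v\rangle|$ over $(0,\eta)$ is $O(\|h\|)$ and tends to $0$. Since $E_\tau f=f+L\phi_\tau(L)f$, the Fourier transforms of $LE_\tau f$ and $E_\tau f$ have at $0^+$, in this mean sense, the values
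\[
-\langle f,E_{-\tau}v\rangle\qquad\text{and}\qquad I_+(f)-\langle f,\phi_{-\tau}(L)v\rangle .
\]
Hence, for these two functions, \eqref{eq:comm} converges in $H^1$, boundedly in $\tau\in[0,t]$. Let $\eta\to0$ and use $\int_0^tE_{t-\tau}Lv\dd\tau=\ii\phi_t(L)v$. We find that $E_tf\in\mathcal D(X^*)$, that $I_+(E_tf)=I_+(f)-\langle f,\phi_{-t}(L)v\rangle$, and that
\begin{multline}\label{eq:commE}
(X^*-2tL-z)E_tf=E_t(X^*-z)f-\frac{\ii}{2\pi}I_+(f)\phi_t(L)v\\
+\frac1{2\pi}\int_0^t\Big(\langle f,E_{-\tau}v\rangle E_{t-\tau}v+\langle f,\phi_{-\tau}(L)v\rangle E_{t-\tau}Lv\Big)\dd\tau .
\end{multline}
Now fix $z\in\C_+$ and take $f(x)=\frac{g(x)-g(z)}{x-z}$. Its Fourier transform on $(0,\infty)$ is $\ii\int_\xi^\infty\ee^{\ii z(\eta-\xi)}\widehat g(\eta)\dd\eta$, so $f$ has the required regularity, and
\[
(X^*-z)f=g,\qquad I_+(f)=2\ii\pi g(z),\qquad\langle f,h\rangle=2\ii\pi H_gh(z)\quad(h\in L^2_+),
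\]
the last identity being Cauchy's formula. Apply $\Omega_t$ to \eqref{eq:commE} and evaluate at $z$. By \eqref{eq:inv}, the left-hand side becomes $g(z)-H_g(\phi_{-t}(L)v)(z)$, and we obtain \eqref{eq:id} at the point $z$.
\end{proof}

We now pair \eqref{eq:id} with $g$ itself. This is what makes pointwise bounds on the nonlinear evolution unnecessary.

\begin{lemma}\label{lem:ineq}
Let $u_0\in H^s$, let $\zeta\in C_c(\R\setminus\{0\})$ with $0\le\zeta\le1$, and set $v_1=\zeta(L)v$, $v_2=L^{-1}v_1$. For $t>0$,
\begin{multline}\label{eq:ineq}
\big|\langle\Omega_tE_tg,g\rangle-\|g\|^2\big|\le C\|g\|\,\|g\|_{L^\infty}|\phi_t(L)v|_*+Ct\|g\|_{L^\infty}^2|v|_*|v-v_1|_*\\
+\big(\|v_1\|+\|Lv_1\|\big)\|g\|_{L^\infty}\int_0^t\big(\|H_gE_{-\tau}v_1\|+\|H_gE_{-\tau}v_2\|+\|H_gv_2\|\big)\dd\tau,
\end{multline}
where $C$ is independent of $t$ and $\zeta$, and depends on $g$ only through $\Lambda$.
\end{lemma}

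\begin{proof}
By Lemma~\ref{lem:scale}, $E_\tau^n\to E_\tau$ strongly, and both sides of \eqref{eq:ineq} pass to the limit along the subsequence defining $\Omega_t$. So we may assume that $u_0$ is a Schwartz function.

Take the inner product of \eqref{eq:id} with $g$. By \eqref{eq:sym} and \eqref{eq:Hankel}, the second and third terms are bounded by the first term in \eqref{eq:ineq}. The integral gives $-\ii Q(v,v)$, where, with $\mathcal B(f,h):=\langle H_gh,H_g\Omega_tf\rangle$,
\[
Q(f,h):=\int_0^t\Big(\mathcal B(E_{t-\tau}f,E_{-\tau}h)+\mathcal B\big(E_{t-\tau}Lf,\phi_{-\tau}(L)h\big)\Big)\dd\tau .
\]
Since $\phi_{-\tau}(L)v_1=(E_{-\tau}-1)v_2$, the last term in \eqref{eq:ineq} bounds $|Q(v_1,v_1)|$. By sesquilinearity, it remains to prove that, for $f,h\in H^1_+$,
\begin{equation}\label{eq:Schur}
|Q(f,h)|\lesssim t\|g\|_{L^\infty}^2|f|_*|h|_* .
\end{equation}
We view $Q$ as a double operator integral, in the spirit of \cite{BS}. If $(e_n)$ is an orthonormal basis of $L^2_+$, then $\mathcal B(f,h)=\sum_n\langle\Omega_tf,H_ge_n\rangle\langle H_ge_n,h\rangle$ by \eqref{eq:sym}, with $\sum_n\|H_ge_n\|^2<\infty$. So there is a finite complex measure $\nu$ on $\R^2$, for which $\lambda$ is integrable, such that
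\[
\mathcal B\big(a(L)f,\overline b(L)h\big)=\int a(\lambda)b(\mu)\dd\nu(\lambda,\mu).
\]
Thus $Q(f,h)=\int m\dd\nu$, where
\[
m(\lambda,\mu)=\int_0^t\ee^{-\ii(t-\tau)\lambda^2}\big(\ee^{-\ii\tau\mu^2}+\lambda\phi_\tau(\mu)\big)\dd\tau=\ii\,\frac{\phi_t(\lambda)-\phi_t(\mu)}{\lambda-\mu}.
\]
Put $m_0(\lambda,\mu)=\int_0^t\ee^{-\ii(t-\tau)\lambda^2-\ii\tau\mu^2}\dd\tau$. The first expression for $m$ gives $\mu(m-m_0)=\lambda(m_0-m_0(\lambda,0))$. The second shows that $m$, like $m_0$, is symmetric, so that also $\lambda(m-m_0)=\mu(m_0-m_0(0,\mu))$. Combining the two relations,
\[
m=m_0+\big(2m_0-m_0(\lambda,0)-m_0(0,\mu)\big)\int_0^\infty\lambda\ee^{-y\lambda^2}\,\mu\ee^{-y\mu^2}\dd y,
\]
which also holds at the origin. Each of $m_0$, $m_0(\lambda,0)$, $m_0(0,\mu)$ is an integral over $[0,t]$ of products $a(\lambda)b(\mu)$ with $|a|=|b|=1$. By \eqref{eq:Hankel}, therefore,
\[
|Q(f,h)|\lesssim t\|g\|_{L^\infty}^2\Big(|f|_*|h|_*+\int_0^\infty|L\ee^{-yL^2}f|_*\,|L\ee^{-yL^2}h|_*\dd y\Big).
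\]
The spectral theorem gives $\int_0^\infty|L\ee^{-yL^2}f|_*^2\dd y\le\frac12|f|_*^2$, and \eqref{eq:Schur} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rad}]
Let $\widehat w\in C_c^\infty(0,\infty)$, let $\chi\in C_c^\infty(0,\infty)$ equal $1$ on the support of $\widehat w$, and set
\[
g_t:=\chi(D)\big(\ee^{\ii\Phi}\ee^{\ii tD^2}w\big).
\]
The function $t^{1/2}\ee^{\ii tD^2}w$ is uniformly bounded and tends to $0$ pointwise, and $\chi(D)$ is the convolution with an integrable function. Together with Lemma~\ref{lem:Dollard}, this gives
\begin{equation}\label{eq:gt}
\|g_t\|_{L^\infty}\lesssim t^{-1/2},\qquad t^{1/2}g_t\to0\text{ pointwise},\qquad\|g_t-\ee^{\ii\Phi}\ee^{\ii tD^2}w\|\to0 .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
t^{1/2}\|H_{g_t}E_{-\theta t}h\|\to0\qquad\text{for all }h\in L^2_+,\ \theta\in[0,1).
\end{equation}
The left-hand side is $O(\|h\|)$, uniformly in $t$ and $\theta$. If $\theta=0$, or if $h$ is an eigenfunction, it is at most $\|t^{1/2}g_t\overline h\|$, which tends to $0$ by dominated convergence. By density, there remains the case $h\in\Hc$, $\theta>0$.

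By Proposition~\ref{prop:W} and the first bound in \eqref{eq:gt}, we may replace $E_{-\theta t}h$ by $\ee^{\ii\Phi}\ee^{\ii\theta tD^2}w'$ with $\widehat{w'}\in C_c^\infty(0,\infty)$, up to an error whose upper limit is arbitrarily small. This function is $O(t^{-1/2})$ in $L^\infty$, so we may next replace $g_t$ by $\ee^{\ii\Phi}\ee^{\ii tD^2}w$. The two gauge factors cancel, and we are left with $\Pi\big(\ee^{\ii tD^2}w\,\overline{\ee^{\ii\theta tD^2}w'}\big)$. Its Fourier transform at $\xi\ge0$ is
\[
\frac1{2\pi}\int\ee^{\ii t((\xi+\eta)^2-\theta\eta^2)}\widehat w(\xi+\eta)\overline{\widehat{w'}(\eta)}\dd\eta .
\]
It vanishes for large $\xi$. The derivative of the phase is $2t(\xi+(1-\theta)\eta)\gtrsim t$ on the support of the integrand, so the integral is $O(1/t)$ uniformly in $\xi\geq0$. This proves \eqref{eq:claim}.

Apply Lemma~\ref{lem:ineq} with $g=g_t$. The functions $t^{-1/2}\phi_t$ are uniformly bounded and tend to $0$ pointwise, so the first term in \eqref{eq:ineq} tends to $0$. So does the third, by the substitution $\tau=\theta t$, \eqref{eq:claim} and dominated convergence. The second term is $O(|v-\zeta(L)v|_*)$ uniformly in $t$, and this is arbitrarily small for a suitable $\zeta$, because $0$ is not an eigenvalue. Hence $\langle\Omega_tE_tg_t,g_t\rangle-\|g_t\|^2\to0$. As $\Omega_tE_t$ is a contraction, $\|\Omega_tE_tg_t-g_t\|\to0$. For $f\in\Hc$, we conclude that
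\[
\limsup_{t\to+\infty}\|\Omega_tf-\ee^{\ii tL^2}f\|\le2\limsup_{t\to+\infty}\|\ee^{\ii tL^2}f-g_t\|=2\|W_+f-w\|,
\]
and $w$ can be taken arbitrarily close to $W_+f$.
\end{proof}

\section{Multisolitons with prescribed parameters}\label{sec:inverse}

In this section we prove Theorem~\ref{thm:inverse}, the soliton parameters being the numbers $p_j=-\langle X^*\varphi_j,\varphi_j\rangle$ of Section~\ref{sec:explicit}. By \cite{Sun} and \cite[Lemma 4.1, Propositions 4.3 and A.1]{GG}, a multisoliton belongs to every $H^r$, it satisfies $v_{\mathrm c}=0$, and every $L^2$ limit of finite multisolitons is a multisoliton. We put $a_j:=c_{p_j}/2=|\lambda_j|$.

\subsection*{Existence}
For finite sequences this is proved in \cite{Sun}. For infinite ones we recall the compactness argument, which is that of \cite{PT2}. Let $U^N$ be the finite multisoliton with parameters $p_1,\dots,p_N$, so that $\|\Pi U^N\|^2=2\pi\sum_{j\le N}a_j$ is bounded. For fixed $j$, the eigenfunctions $\varphi_j^N$ are bounded in $H^1$. The distance from $-a_j$ to the rest of the spectrum is bounded below, so $X^*\varphi_j^N$ is bounded in $L^2$ by \eqref{eq:gamma}. Hence $(\varphi_j^N)_N$ is relatively compact in $L^2$.

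Along a subsequence, $U^N\rightharpoonup U_0$ and, for every $j$, $\varphi_j^N\to\varphi_j$ and $X^*\varphi_j^N\rightharpoonup X^*\varphi_j$ in $L^2$. Then $L_{U_0}\varphi_j=-a_j\varphi_j$ and $-\langle X^*\varphi_j,\varphi_j\rangle=p_j$. By (B) and Bessel's inequality,
\[
2\pi\sum_ja_j\le\|\Pi U_0\|^2\le\lim_N\|\Pi U^N\|^2=2\pi\sum_ja_j .
\]
So $L_{U_0}$ has no other eigenvalue and $U^N\to U_0$ strongly. Thus $U_0$ is a multisoliton with parameters $(p_j)$.

\subsection*{Uniqueness}
Let $U_0$ be a multisoliton with parameters $(p_j)$. Fix $z\in\C_+$ and set $Y_j=\sqrt{2\pi a_j}\,\varphi_j(z)$. Bessel's inequality gives $\sum_j|\varphi_j(z)|^2<\infty$, so $Y\in\ell^1$, and $\Pi U_0(z)=\sum_jY_j$. Since $v_{\mathrm c}=0$, formulas \eqref{eq:gamma} and \eqref{eq:Omegaphi} at $t=0$ read
\begin{equation}\label{eq:system}
(z+p_j)Y_j-\ii\sum_{k\ne j}\frac{Y_k}{a_j-a_k}=\ii b\qquad\text{for all }j,
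\end{equation}
with $b=1$.

Consider any $\ell^1$ solution of \eqref{eq:system} with $b\in\{0,1\}$. Let $\psi\in C^1([0,\infty))$ be real, and let $\psi[a,a']$ be its divided difference, equal to $\psi'(a)$ if $a=a'$. Multiply \eqref{eq:system} by $2\psi(a_j)\overline{Y_j}$, sum over $j$ and take imaginary parts. As $2\Im p_j=1/a_j$, we obtain
\begin{multline}\label{eq:quad}
\sum_j\Big(2\Im z\,\psi(a_j)+\frac{\psi(a_j)}{a_j}+\psi'(a_j)\Big)|Y_j|^2-\sum_{j,k}\psi[a_j,a_k]\overline{Y_j}Y_k\\
=2b\Re\sum_j\psi(a_j)Y_j .
\end{multline}
This is legitimate if the sequence is finite, or if $\psi$ vanishes near $0$. It remains true if $\psi(0)=0$. Indeed, such a $\psi$ can be cut off near $0$ with uniformly bounded derivative, and dominated convergence applies since $Y\in\ell^1$. For $\epsilon>0$, set
\[
F(\epsilon):=\sum_j\frac{Y_j}{a_j+\epsilon}.
\]

For a finite multisoliton, take $\psi(a)=1/(a+\epsilon)$. The first sum in \eqref{eq:quad} is nonnegative, so $|F(\epsilon)|^2\le2\Re F(\epsilon)$, and $|F(\epsilon)|\le2$. For any multisoliton, $F(\epsilon)$ is the value at $z$ of $(|L_{U_0}|+\epsilon)^{-1}\Pi U_0$. Applying \eqref{eq:conv} to the partial sums of $U_0=\sum_kR_{q_k}$, we see that $|F(\epsilon)|\le2$ in general.

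Finally, suppose that two multisolitons have the same parameters, and let $Y$ now denote the difference of the two associated sequences. It solves \eqref{eq:system} with $b=0$, and $|F(\epsilon)|\le4$. Take $\psi(a)=a/(a+\epsilon)$, for which $\psi[a,a']=\epsilon(a+\epsilon)^{-1}(a'+\epsilon)^{-1}$. Then \eqref{eq:quad} yields
\[
\sum_j\frac{|Y_j|^2}{a_j+\epsilon}\le\epsilon|F(\epsilon)|^2\le16\epsilon .
\]
Letting $\epsilon\to0$ gives $Y=0$. As $z$ is arbitrary, the two multisolitons coincide.\qed

\section{Soliton resolution for arbitrary data}\label{sec:res}

By Propositions~\ref{prop:W} and~\ref{prop:rad} and Lemma~\ref{lem:Dollard},
\begin{equation}\label{eq:radfinal}
\lim_{t\to\pm\infty}\|\Omega_tf-\mathcal S(t)W_\pm f\|=0,\qquad f\in\Hc .
\end{equation}
Lemma~\ref{lem:Dollard} and the dispersive estimate also show that, for $w\in L^2_+$, $\mathcal S(t)w$ tends weakly to $0$ after arbitrary time-dependent translations. We next identify the solitons, adapting the argument of \cite{GGM,GG}.

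\begin{lemma}\label{lem:sol}
For every $j$, $\big\|\sqrt{2\pi|\lambda_j|}\,\Omega_t\varphi_j-\Pi R_{p_j}(\cdot-c_{p_j}t)\big\|\to0$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
Let $z\in\C_+$. We have $\Omega_tf(z-2t\lambda_j)\to0$ when $f=\varphi_k$ with $k\ne j$, by \eqref{eq:Omegaphi}, and when $f\in\Hc$, by \eqref{eq:radfinal}. By density this holds for all $f\perp\varphi_j$, in particular for $f=\gamma_j$. Then \eqref{eq:Omegaphi} gives
\[
\sqrt{2\pi|\lambda_j|}\,\Omega_t\varphi_j(z-2t\lambda_j)\to\frac{\ii}{z+p_j}=\Pi R_{p_j}(z).
\]
The convergence therefore holds weakly in $L^2_+$. It is strong, because $\|\Omega_t\varphi_j\|\le1$ and $\|\Pi R_{p_j}\|^2=2\pi|\lambda_j|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sequence $(p_j)$ is admissible by Lemma~\ref{lem:Omega} and \eqref{eq:decomp}. By the intertwining property and \eqref{eq:scale}, $W_\pm$ extends to the continuous spectral subspace of $H^s_+$ and is bounded there. Define real functions $u_\infty^\pm\in H^s$ by
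\[
\Pi u_\infty^\pm:=W_\pm v_{\mathrm c}.
\]
For $\zeta\in C_c(0,\infty)$ we have $\|\zeta(D)\Pi u_\infty^\pm\|=\|\zeta(L)v\|$, so $|\widehat u_\infty^+|=|\widehat u_\infty^-|$. Using $\Pi u(t)=\Omega_tv$ and \eqref{eq:decomp}, we write the image under $\Pi$ of the function in \eqref{eq:res1} as
\begin{multline*}
\sum_{j\le N}\Big(\sqrt{2\pi|\lambda_j|}\,\Omega_t\varphi_j-\Pi R_{p_j}(\cdot-c_{p_j}t)\Big)+\big(\Omega_t-\mathcal S(t)W_\pm\big)\zeta(L)v\\
+\Omega_t\sum_{j>N}\sqrt{2\pi|\lambda_j|}\,\varphi_j+\big(\Omega_t-\mathcal S(t)W_\pm\big)\big(1-\zeta(L)\big)v_{\mathrm c}.
\end{multline*}
The first line tends to $0$ in $L^2$, by Lemma~\ref{lem:sol} and \eqref{eq:radfinal}. It is bounded in $H^{s+1}$ by Lemma~\ref{lem:Omega}, so it tends to $0$ in $H^s$. Uniformly in $t$, the $H^s$ norm of the second line is at most
\[
C\Big(\sum_{j>N}|\lambda_j|\Big)^{1/2}+C\big\|(L+\kappa)^s(1-\zeta(L))v_{\mathrm c}\big\|.
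\]
Letting $\zeta$ increase to $\one_{(0,\infty)}$ and then $N\to\infty$, we obtain \eqref{eq:res1}.

Let $U$ be the multisoliton solution with parameters $(p_j)$ given by Theorem~\ref{thm:inverse}. Its datum lies in $H^s$ and has $v_{\mathrm c}=0$, so $U$ satisfies \eqref{eq:res1} with no radiation term. Subtracting the two statements gives \eqref{eq:res2}. Moreover, \eqref{eq:res1} shows that $u(t,\cdot+ct)$ converges weakly to $R_{p_j}$ if $c=c_{p_j}$, and to $0$ for all other $c$. Any multisoliton solution satisfying \eqref{eq:res2} has the same weak limits, hence the same parameters, and is equal to $U$ by Theorem~\ref{thm:inverse}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Consider $t\to+\infty$ and put $F(x)=\ee^{\ii\Phi(-x)}$. The replacement is possible exactly when $F(T\xi)\widehat u_\infty^+(\xi)$ converges in $L^2((0,\infty),\langle\xi\rangle^{2s}\dd\xi)$ as $T\to+\infty$. If the means of $F$ tend to $\ell$ with $|\ell|=1$, then those of $|F-\ell|^2$ tend to $0$. So $F(T\cdot)\to\ell$ locally in measure, which is sufficient.

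Conversely, suppose that the convergence holds and that $u_\infty^+\ne0$. Then $F(T\cdot)$ converges in measure on some set of positive measure, hence on each of its dilates. The rational dilates cover almost all of $(0,\infty)$, so $F(T\cdot)$ converges locally in measure on $(0,\infty)$. The limit has modulus one and is invariant under dilations, so it is a constant $\ell$. Therefore $\frac1T\int_0^TF=\int_0^1F(T\xi)\dd\xi\to\ell$. The case $t\to-\infty$ is the same.

(ii) Since $|\widehat{R_p}(\xi)|=2\pi\ee^{-|\xi|/c_p}$ and $c_{p_j}\le c_{p_1}$, the $H^s$ inner product of arbitrary translates of $R_{p_j}$ and $R_{p_k}$ is $O(\min(c_{p_j},c_{p_k}))$. Hence
\[
\Big\|\sum_{j>N}R_{p_j}(\cdot-c_{p_j}t)\Big\|_{H^s}^2\lesssim\sum_{j>N}jc_{p_j}
\]
uniformly in $t$, and the first assertion follows from \eqref{eq:res1}. For the second, take the multisoliton with parameters $p_j=\ii/c_j$. Using $\langle R_p,R_q\rangle=4\pi\Im(p+q)/|p-\overline q|^2$ and monotone convergence, we find
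\[
\|\usol(t)\|^2=\sum_{j,k}\frac{4\pi(c_j^{-1}+c_k^{-1})}{(c_j^{-1}+c_k^{-1})^2+t^2(c_j-c_k)^2}\ge\frac{2\pi}{1+t^2c_1^4}\sum_{j,k}\min(c_j,c_k)=\infty .
\]

(iii) We have $\|R_p\|_{\dot H^r}=C_rc_p^{r+1/2}$ and $\|R_p\|_{L^\infty}=2c_p$. So the tails of the series $\usol$ tend to $0$ uniformly in $t$, in $L^\infty$ and in $\dot H^r$ for $r\ge1/2$. By \eqref{eq:res1} and the Sobolev embedding, it only remains to check that $\|\mathcal S(t)w\|_{L^\infty}\to0$ for $w\in H^s_+$, $s>1/2$. By density we may take $\widehat w\in C_c^\infty(0,\infty)$. With $g_t$ as in \eqref{eq:gt}, Lemma~\ref{lem:Dollard} gives $\mathcal S(t)w=g_t+\chi(D)\,o_{L^2}(1)$, which tends to $0$ in $L^\infty$.
\end{proof}

\begin{remark}\label{rem:ex}
Let $u_0(x)=-\epsilon(1+x^2)^{-1/2}$ with $\epsilon>0$. Then $L\ge0$, so there is no soliton and $\|u_\infty^\pm\|=\|u_0\|\neq0$. Since $\Phi(\mp x)=\pm\epsilon\log(2x)+o(1)$ as $x\to+\infty$, the modulus of the means in Corollary~\ref{cor}\textup{(i)} tends to $(1+\epsilon^2)^{-1/2}<1$. This solution is purely radiative, with a logarithmically divergent phase, and it is not asymptotic to any solution of the linearized equation.
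\end{remark}

\end{document}
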